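\documentclass{iopjournal}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[numbers,sort&compress]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bfo}{\beta_{\rm fo}}
\newcommand{\vfo}{v_{\rm fo}}

\begin{document}

\articletype{Paper}

\title{Lifetime of the supercooled phase after a temperature quench in
  $q$-state Potts models in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{First-order transitions, Metastability, Nucleation, Rigorous results}

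\begin{abstract}
We determine how long the disordered phase of the $q$-state Potts model on $\ZZ^d$, $d\ge3$, survives a quench from the first-order transition point $\bfo$ to $\beta=(1+\delta)\bfo$. The system is infinite and evolves by checkerboard heat-bath dynamics. For every sufficiently large fixed $q$, we prove that the lifetime $\tau$ satisfies $\ln\tau\asymp\delta^{-(d-1)}$ as $\delta\to0^+$. The upper bound holds for every $q$ with a nonzero latent heat. The constant in the lower bound is the one predicted by nucleation and growth, to leading order in $\ln q$. In three dimensions the phase change therefore occurs at values of order one of $(\ln t)^{1/2}\delta$. This disproves, for large $q$, the recently proposed scaling in $(\ln t)^{3/2}\delta$ and the associated law $\ln\tau\sim\delta^{-2/3}$. Since the dynamics is not monotone, the proof uses a multiscale entropy argument, which shows that the free energy stored by the quench cannot speed up nucleation appreciably.
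\end{abstract}

\section{Introduction}
\label{intro}

A system cooled slightly past a first-order transition (FOT) stays in its high-temperature phase until droplets of the stable phase appear and invade it~\cite{Binder,RTMS}. Here we determine the time scale $\tau$ of this process for the $q$-state Potts model in dimension $d\ge3$. The system starts in the disordered state at the inverse transition temperature $\bfo$ and relaxes at $\beta=(1+\delta)\bfo$. The thermodynamic limit is taken first, and then $\delta\to0^+$ at fixed $q$.

Pelissetto, Rossini and Vicari~\cite{PRV} recently studied this protocol for $d=3$. They argued that, for all $q\ge3$, the energy density becomes a function of $\rho=(\ln t)^{3/2}\delta$ with a jump at a finite value $\rho_s$, so that $\ln\tau\approx(\rho_s/\delta)^{2/3}$. They supported this with simulations at $q=6$. The same exponent was reported for slow temperature ramps~\cite{PRVslow}, but it does not describe 3D Ising data~\cite{PV}. Classical nucleation theory predicts instead $\ln\tau\sim\delta^{-(d-1)}$~\cite{Binder,RTMS}; the corresponding variable has also been considered for ramps in scalar field theories~\cite{SFS}.

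For the low-temperature Ising model in a small field, Schonmann~\cite{Sch} proved the classical exponent, and Schonmann and Shlosman~\cite{SS} found the exact constant in $d=2$. Both proofs use the monotonicity of the Ising dynamics, which the Potts dynamics lacks. Rigorous work on the Potts heat-bath dynamics includes mixing times on finite tori for $\beta\ge\bfo$~\cite{BCT} and $\beta<\bfo$~\cite{BGPZ}, the mean-field model~\cite{Cuff}, and fixed finite lattices in the zero-temperature limit~\cite{BGN}. These results do not give the lifetime in the protocol above.

We prove that $\ln\tau\asymp\delta^{-(d-1)}$ for all large $q$, for the initial state and the dynamics of Ref.~\cite{PRV}. In three dimensions, for any $\lambda<1/27$, large $q$ and small $\delta$,
\begin{equation}
  \lambda\,\frac{\ln q}{\delta^{2}}\;\le\;\ln\tau\;\le\;
  \frac{C}{\Delta_h^2}\,\frac{\ln q}{\delta^{2}},
  \label{main3d}
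\end{equation}
where $\Delta_h$ is the rescaled latent heat and $C$ is an absolute constant. The upper bound only requires $\Delta_h>0$. The lower bound is the main result, and it excludes a phase change at any finite $\rho$.

Section~\ref{moddyn} defines the model and the protocol, and Sec.~\ref{scaling} states the theorems. The proofs follow: Sec.~\ref{statics} constructs a supercooled ensemble, Sec.~\ref{relax} shows that its small droplets relax quickly, and Sec.~\ref{evol} treats the evolution after the quench. Section~\ref{conclu} lists what remains open.

\section{Model and quench protocol}
\label{moddyn}

\subsection{The $q$-state Potts model}

The spins $\sigma_x\in\{1,\dots,q\}$ live on a periodic cubic lattice of even side $L$ in dimension $d\ge3$. The Hamiltonian and the rescaled energy density are
\begin{equation}
  H=\sum_{\langle xy\rangle}\mathbf 1\{\sigma_x\ne\sigma_y\},\qquad
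  E=\frac{q}{d(q-1)}\,\frac{\langle H\rangle}{L^d}.
\end{equation}
Let $\bfo\in(0,\infty)$ be the transition point. We write $E_+$ and $E_-$ for the limits of the infinite-volume equilibrium energy as $\beta\uparrow\bfo$ and $\beta\downarrow\bfo$, respectively, and $\Delta_h=E_+-E_-$.

We use two known facts. For $\beta<\bfo$ the Gibbs state is unique and its random-cluster representation has no infinite cluster~\cite{Grimmett}. For large $q$~\cite{KS,LMMRS,BCT},
\begin{equation}
  \Delta_h>0,\qquad \bfo=\frac1d\ln q+O(q^{-1/d}).
  \label{betafo}
\end{equation}

\subsection{Quench protocol}

The initial state is the equilibrium state at $\beta_i$, where
\begin{equation}
  (1-\delta)\bfo\le\beta_i<\bfo.
  \label{betai}
\end{equation}
All estimates are uniform in $\beta_i$, so they include the choice $\beta_i=\bfo^-$ of Ref.~\cite{PRV}. One unit of time consists of two half-sweeps at $\beta=(1+\delta)\bfo$. The first resamples every even spin from its conditional Gibbs distribution, and the second does the same for the odd spins. We denote by $E(t)$ the mean energy density at time $t$ in the limit $L\to\infty$. This limit exists because information travels at most one lattice spacing per half-sweep.

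\section{Scaling behavior in the thermodynamic limit}
\label{scaling}

We first recall the nucleation-and-growth heuristics~\cite{RTMS,Sch}. For large $q$, an ordered cube of side $R$ costs a free energy $(R^{d-1}-\delta R^d)\ln q$ in units of the temperature. The maximum is attained at $R=(d-1)/(d\delta)$ and equals $(d-1)^{d-1}d^{-d}\delta^{1-d}\ln q$. A site orders once a critical droplet has appeared in its past, a space-time region of volume $t^{d+1}$. This suggests $\ln\tau\approx\lambda_d\,\delta^{1-d}\ln q$ and the scaling variable $\hat\rho$, where
\begin{equation}
  \lambda_d=\frac{(d-1)^{d-1}}{(d+1)\,d^{\,d}},\qquad
  \hat\rho=(\ln t)^{1/(d-1)}\,\delta .
\end{equation}
In particular $\lambda_3=1/27$. The variable $\rho$ of Ref.~\cite{PRV} compares the bulk gain $\delta R^d$ with the thermal energy, whereas $\hat\rho$ compares it with the surface cost $R^{d-1}$.

\begin{theorem}
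\label{thm1}
Let $d\ge3$ and $0<\lambda<\lambda_d$. There is $q_0(d,\lambda)$ such that, for each fixed $q\ge q_0$,
\[
  \lim_{\delta\to0^+}\ \sup\big\{|E(t)-E_+| \;:\;
  t\le\exp(\lambda\,\delta^{1-d}\ln q)\big\}=0,
\]
uniformly over the initial states~(\ref{betai}).
\end{theorem}

\begin{theorem}
\label{thm2}
Let $d\ge3$. There is $C=C(d)$ such that, for every $q\ge2$ and $\rho_0>0$,
\[
  \limsup_{\delta\to0^+}\ \sup\big\{|E(t)-E_-|\;:\;\hat\rho\ge\rho_0\big\}
  \le \frac{C(\ln q)^{1/(d-1)}}{\rho_0},
\]
uniformly in $\beta_i<\bfo$.
\end{theorem}

Following Ref.~\cite{PRV}, let $\tau$ be a time at which $E(t)$ crosses $(E_++E_-)/2$. For $q\ge q_0$ and small $\delta$, the theorems show that every such time satisfies
\begin{equation}
  \lambda\ln q\;\le\;\delta^{d-1}\ln\tau\;\le\;(3C/\Delta_h)^{d-1}\ln q ,
\end{equation}
which is Eq.~(\ref{main3d}) for $d=3$. Moreover $E(t)\to E_+$ at every fixed value of $\rho=(\ln t)^{d/(d-1)}\delta$.

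The difficulty in Theorem~\ref{thm1} comes from the initial state. Nucleation is rare in a restricted ensemble without supercritical droplets. However, the initial state differs from that ensemble by an extensive free energy, and in the relevant volume $t^d$ this exceeds the nucleation barrier by an exponentially large factor. We must show that the excess is dissipated before it can be collected into one droplet. We do so scale by scale. A droplet of surface of order $m$ has probability at most $q^{-cm}$, but relaxes within a time $C^m$, with $C$ independent of $q$.

Throughout the proofs, $c,C>0$ depend only on $d$ and may change from line to line. In the proof of Theorem~\ref{thm1} we fix $\varepsilon\in(0,1/2)$ with $(1-\varepsilon)^d\lambda_d>\lambda$, then take $q$ large, and then $\delta$ small. Constants $C_q$ may also depend on $q$ and $\varepsilon$. Distances are in the sup norm, and $\theta=q^{1/(2d)}$.

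\section{Static properties of the supercooled phase}
\label{statics}

\subsection{Clusters and a Peierls bound}

We use the Edwards--Sokal representation~\cite{ES,Grimmett} on finite sets $G\subset\ZZ^d$ with free boundary conditions. A configuration $\eta$ consists of spins and of a set of open edges, each joining equal spins. Its weight is $v^{|\eta|}$, where $|\eta|$ is the number of open edges and $v=e^\beta-1$. Let $Z_G$ be the partition function and $\mu_{G,v}$ the probability measure. The edge marginal satisfies the FKG inequality and increases with $G$. We define $v_i$ and $\vfo$ from $\beta_i$ and $\bfo$ in the same way. By Eq.~(\ref{betafo}), $v\le2\theta^2$.

A \emph{cluster} $\cC$ is a connected component of the open graph, together with its color and its open edges. We write $[\eta]_X$ for the collection of clusters that meet a set $X$.

A \emph{hull} is a finite connected set $S\subset\ZZ^d$ with connected complement. The hull $\bar\cC$ of a connected set is obtained by filling its holes. The edge boundary $\partial S$ of a hull is connected, if edges on a common unit square are regarded as adjacent~\cite{Timar}. Hence at most $C^b$ hulls with $|\partial S|=b$ contain a given site.

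We measure size by the number $\|S\|$ of axis-parallel lattice lines that meet $S$. This quantity increases with $S$, is unchanged by filling holes, and exceeds the diameter of a connected set. Also
\begin{equation}
  2\|S\|\le|\partial S|,\qquad |S|\le(\|S\|/d)^{d/(d-1)},
  \label{LW}
\end{equation}
the second bound being a consequence of the Loomis--Whitney inequality~\cite{LW}.

Let $O_S$ be the event that all sites of $S$ incident to $\partial S$ lie in one cluster. We say that $S$ \emph{occurs} if it is the hull of a cluster. Equivalently, $\partial S$ is closed and $O_S$ holds.

\begin{lemma}
\label{peierls}
For $v'\le\vfo$ and every hull $S$, we have $\mu_{S,v'}(O_S)\le q\,(2/\theta)^{|\partial S|}$.
\end{lemma}

Bounds of this kind are usually obtained from Pirogov--Sinai theory~\cite{LMMRS}. We give a direct proof because we need the exact power of $\theta$.

\begin{proof}
By continuity we may take $v'<\vfo$. Let $\phi$ be the infinite-volume measure, and let $f=\lim|G|^{-1}\ln Z_G\ge\ln q$, the limit being along cubes.

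We use a Shearer-type inequality. Let $\psi$ be a function of finite sets of sites, or of edges, that is invariant under lattice symmetries and vanishes on $\emptyset$. Suppose that its increments $\psi(F\cup\{e\})-\psi(F)$ are bounded and increase with $F$. Then $\psi(F)/|F|$ is at most its limit along cubes. To see this, enumerate a large cube and telescope $\psi$ along each image of $F$ inside it. Bound every increment by the corresponding increment for the cube, and sum over the images.

First take $\psi(S)=\ln\phi(\text{all sites of $S$ are isolated})$, whose increments increase by FKG. Since $e^{\psi(S)}=\phi(\partial S\text{ closed})\,q^{|S|}/Z_S$, the limit is $\ln q-f$. Therefore
\begin{equation}
  \phi(\partial S\text{ closed})\le Z_S\,e^{-f|S|}.
  \label{sh1}
\end{equation}
Next take $\psi(F)=-\ln\phi^1_F(\text{all edges of $F$ are open})$, where $\phi_F^1$ is the random-cluster measure on $F$ with all other edges open. Its increments increase, and the limit is $f/d-\ln v'$. The edge set $F$ of $S$ has $d|S|-|\partial S|/2$ elements, so
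\begin{equation}
  Z_S\,\mu_{S,v'}(O_S)\le q\,v'^{|F|}e^{\psi(F)}\le q\,e^{f|F|/d}
  \le q\,e^{f|S|}\theta^{-|\partial S|}.
  \label{sh2}
\end{equation}
Together these give $\phi(S\text{ occurs})\le q\theta^{-|\partial S|}$. If $|S|\ge2$, then $|\partial S|\ge4d-2$ and this is at most $\theta^{-|\partial S|/3}$. All clusters are finite, so an edge is open with probability at most $1/2$. By FKG and Eq.~(\ref{sh1}), $Z_S\ge2^{-|\partial S|}e^{f|S|}$. Inserting this into Eq.~(\ref{sh2}) proves the lemma.
\end{proof}

\subsection{Restricted ensembles}

Define a length $\ell$ slightly below the critical one, a maximal size $M$ and a barrier $\Gamma$ by
\begin{equation}
  (v/\vfo)^{d\ell}=\theta^{2(1-\varepsilon)(d-1)},\qquad
  M=\lfloor d\ell^{d-1}\rfloor,\qquad \Gamma=\frac{M\ln q}{d^2}.
\end{equation}
At fixed $q$ we have $M\asymp\delta^{1-d}$, and Eq.~(\ref{betafo}) gives
\begin{equation}
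  \lim_{q\to\infty}\lim_{\delta\to0}\frac{\delta^{d-1}\Gamma}{\ln q}
  =(1-\varepsilon)^{d-1}(d+1)\lambda_d .
  \label{Gammalim}
\end{equation}
For $d\le m\le M$, let $\pi^m_G$ be $\mu_{G,v}$ conditioned on $\|\cC\|\le m$ for all clusters, and set $\pi_G=\pi_G^M$. Such restricted ensembles go back to Refs.~\cite{CCO,Sch}. If $S$ is a hull with $\|S\|\le m$ and $\partial S$ is closed, the restriction has no effect inside $S$.

For a hull with $b=|\partial S|$, define
\begin{equation}
  z(S)=q\,(2/\theta)^{b}\,\theta^{2(1-\varepsilon)(d-1)|S|/\ell}
  \label{zdef}
\end{equation}
if $\|S\|\le M$, and omit the last factor otherwise. Then
\begin{equation}
  z(S)\le q\,2^b\theta^{-b/d},\qquad\text{and}\qquad
  z(S)\le q^{-cb}\quad\text{if }|S|\ge2 .
  \label{zbound}
\end{equation}
The first bound holds because $\|S\|\le M$ implies $|S|\le\ell b/(2d)$, by Eq.~(\ref{LW}). It implies the second when $b\ge4d^2$. For $4d-2\le b<4d^2$, the last factor in Eq.~(\ref{zdef}) is at most $2$, and $q\theta^{-b}\le\theta^{-b/3}$.

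Call an edge a \emph{wall} if it belongs to $\partial S$ for an occurring hull with $|S|\ge2$.

\begin{lemma}
\label{walls}
The following bounds hold for $\pi^m_G$ and for $\mu_{G,v_i}$, uniformly in $G$ and $m$.

(a) Distinct hulls $S_1,\dots,S_k$ all occur with probability at most $\prod_jz(S_j)$.

(b) For any edge set $F$, the sum of $\prod_j z(S_j)$ over minimal families of hulls with $|S_j|\ge2$ whose boundaries cover $F$ is at most $q^{-c|F|}$. In particular, $F$ consists of walls with probability at most $q^{-c|F|}$.

(c) Let $\eta,\eta'$ be independent, each with one of these laws, possibly on different sets. Let $K_x$ be the component of $x$ in the union of their open graphs. Then $\PP(|K_x|\ge2,\ |\partial\bar K_x|\ge b)\le q^{-cb}$.
\end{lemma}

\begin{proof}
(a) Occurring hulls are disjoint or nested. Choose $S_k$ containing no other $S_j$, and condition on $\partial S_k$ being closed and on the configuration outside $S_k$. This determines whether the other hulls occur, and leaves the unrestricted free measure on $S_k\cap G$. By monotonicity we may replace $S_k\cap G$ by $S_k$. Changing $\vfo$ to $v$ multiplies probabilities by at most $(v/\vfo)^{d|S_k|}$. Lemma~\ref{peierls} thus bounds the conditional probability of $O_{S_k}$ by $z(S_k)$, and we iterate.

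(b) Each member of a minimal family covers an edge of $F$ that no other member covers, and $\sum_j|\partial S_j|\ge|F|$. By Eq.~(\ref{zbound}), the sum is at most
\[
  q^{-c|F|/2}\prod_{e\in F}\Big(1+\sum_{S:\,e\in\partial S}q^{-c|\partial S|/2}\Big)
  \le(2q^{-c/2})^{|F|}.
\]

(c) If $|K_x|\ge2$, every edge of $\partial\bar K_x$ is a wall of $\eta$ or of $\eta'$. Sum the bound (b) over the possible hulls and over the divisions of their boundary into two parts.
\end{proof}

The next lemma follows by exchanging two samples on components $K_x$, in the spirit of disagreement percolation~\cite{vdB}. Put $h=\ln(v/v_i)$, so that $\delta\le h\le C_q\delta$.

\begin{lemma}
\label{mixing}
(a) Let $X\subset G'\subset G$ with ${\rm dist}(X,G\setminus G')\ge r$. The laws of $[\eta]_X$ under $\pi_G$ and $\pi_{G'}$ differ by at most $|X|q^{-cr}$ in total variation. The same holds for $\mu_{G,v_i}$ and $\mu_{G',v_i}$.

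(b) Let ${\rm dist}(X,X')\ge r+2m$. Under $\pi^m_G$, the joint law of $[\eta]_X$ and $[\eta]_{X'}$ is at most $\exp(4|G|^2q^{-cr})$ times the product of its marginals.

(c) If $|X|\le2$, the laws of $[\eta]_X$ under $\mu_{G,v_i}$ and $\pi_G$ differ by at most $h/4$. For any $X$, and any collection $a$ of clusters with $\|\cC\|\le M$,
\[
  \mu_{G,v_i}([\eta]_X=a)\le e^{h|X|}\,\pi_G([\eta]_X=a).
\]
\end{lemma}

\begin{proof}
(a) If all $K_x$ with $x\in X$ lie in $G'$, exchanging the two samples on them preserves the joint weight. Lemma~\ref{walls}(c) bounds the probability of the complementary event.

(b) In each ensemble, with $Z$ now denoting its own partition function,
\begin{equation}
  \PP([\eta]_X=a)=v^{|a|}\frac{Z_{G\setminus a}}{Z_G},\qquad
  \PP(x\text{ isolated})=q\,\frac{Z_{G\setminus x}}{Z_G}\ge\frac12 .
  \label{ratio}
\end{equation}
Exchanging two samples on $K_y$ shows that the covariance of the events that $x$ and $y$ are isolated is at most $\PP(y\in K_x)\le q^{-c|x-y|}$. Hence, for every $G$,
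\[
  \frac{Z_{G\setminus\{x,y\}}\,Z_G}{Z_{G\setminus x}\,Z_{G\setminus y}}\le1+4q^{-c|x-y|}.
\]
The ratio in (b) telescopes into at most $|G|^2$ such factors, each with $|x-y|\ge r$.

(c) The exchange on $K_x$ is allowed unless $\|K_x\|>M$, which has probability at most $q^{-cM}=o(h)$. It changes the logarithm of the joint weight by at most $hd|K_x|\mathbf 1\{|K_x|\ge2\}$, whose mean is at most $h/16$ for large $q$. This proves the first claim.

It follows that the two probabilities that a site is isolated have ratio at most $e^h$, in any set $G$. Remove the sites of $a$ one at a time in Eq.~(\ref{ratio}). The ratio of the two probabilities of $a$ gains at most $e^h$ per site and a factor $e^{-h}$ per open edge. The number of sites exceeds the number of open edges by at most the number of clusters, which is at most $|X|$.
\end{proof}

\section{Relaxation of small droplets}
\label{relax}

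\subsection{A Poincar\'e inequality}

The \emph{star} of $x$ consists of its spin and its incident edges. Resampling a star under $\mu_{G,v}$ acts on the spins exactly as the heat-bath update. A \emph{move} is a change of one star. For a measure $\pi$, let $\Var_x$ be the variance conditional on everything outside the star of $x$, and put $\cE(u)=\sum_x\pi(\Var_xu)$. For $\pi=\pi^m_Y$,
\begin{equation}
  \sum_{\text{moves }\zeta\to\zeta'}\pi(\zeta)\,[u(\zeta)-u(\zeta')]^2\le C_q\,\cE(u),
  \label{moves}
\end{equation}
where both configurations belong to the support of $\pi$. Below, $m_*$ is a large constant that may depend on $q$.

\begin{lemma}
\label{poincare}
Let $m_*\le m\le M$, $|Y|\le(6m^2)^d$ and $\pi=\pi^m_Y$. Then $\Var_\pi u\le C^m\cE(u)$ for all $u$.
\end{lemma}

The usual canonical-path bound~\cite{JS,Sch,Mar} loses a power of $q$ for every edge that is cut. We recover this loss from the Peierls weights.

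\begin{proof}
\emph{Step 1: removing one droplet.} We claim that
\begin{equation}
  \sum_{S}\ \sum_{\eta:\,S\text{ occurs}}\ \sum_{\eta'}
  \pi(\eta)\,\mu_{S\cap Y,v}(\eta')\,[u(\eta)-u(\hat\eta)]^2\le C^m\cE(u).
  \label{onedrop}
\end{equation}
Here $S$ runs over hulls with $|S|\ge2$ and $\|S\|\le m$, and $\hat\eta$ is $\eta$ with its part in $S$ replaced by $\eta'$.

For each $S$, choose an axis such that at most $M/d\le\ell^{d-1}$ lines parallel to it meet $S$. Order $\ZZ^d$ lexicographically with this coordinate first. For $x\in S\cap Y$, split $S\cap Y$ into the set $Y_1$ of sites $\le x$ and the set $Y_2$ of sites $>x$. Call an edge a \emph{cut edge} if it joins a site $\le x$ to a site $>x$. Every line carries at most one cut edge, and the cut edges not parallel to the axis lie in the layer of $x$.

Let $\zeta^x$ agree with $\eta'$ on $Y_1$ and with $\eta$ elsewhere, with all edges between $Y_1$ and $Y_2$ closed. As $x$ increases, these configurations form a path of at most $|Y|$ moves from $\eta$ to $\hat\eta$. The path stays in the support of $\pi$, since $\partial S$ stays closed. Fix the axis, $x$ and $\zeta$, and let $w$ be the total weight of the triples $(S,\eta,\eta')$ with $\zeta^x=\zeta$. By Cauchy--Schwarz and Eq.~(\ref{moves}), it suffices to prove $w\le C^m\pi(\zeta)$.

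Triples with $Y_2=\emptyset$ contribute at most $\pi(\zeta)\sum_{S\ni x}z(S)\le\pi(\zeta)$. For the others, let $\xi$ be the restriction of $\eta$ to $Y_1$, and $\xi'$ that of $\eta'$ to $Y_2$. Let $F$ and $F'$ be the sets of edges between $Y_1$ and $Y_2$ that are open in $\eta$ and $\eta'$. Since $Z_{S\cap Y}\ge Z_{Y_1}Z_{Y_2}$,
\begin{equation}
  \pi(\eta)\,\mu_{S\cap Y,v}(\eta')\le\pi(\zeta)\cdot
  v^{|F|}\mu_{Y_1,v}(\xi)\cdot v^{|F'|}\mu_{Y_2,v}(\xi').
  \label{encode}
\end{equation}

Consider a cluster of $\xi$ incident to $k\ge1$ edges of $F$. Its color is prescribed by $\zeta$. Let $S'\subset S$ be its hull and $b=|\partial S'|\ge2k$. A layer of $S'$ perpendicular to the axis has $n\le\min(b,\ell^{d-1})$ sites. By Eq.~(\ref{LW}) in dimension $d-1$, it meets at least $(d-1)n/\ell$ lines of that layer. Count these lines in all layers except that of $x$, and add the $k$ lines of the cut edges. This gives
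\[
  b/2\ge k+(d-1)(|S'|-b)/\ell .
\]
With Eq.~(\ref{zdef}), $v\le2\theta^2$ and $\theta^{2d/\ell}\le2$, we obtain
\begin{equation}
  v^k\,z(S')/q\le 8^b\,\theta^{-\varepsilon(b-2k)} .
  \label{cancel}
\end{equation}
For large $q$, the sum of the right side over hulls containing a given site with $b\ge2k$ is at most $C^k$.

For each cluster of $\xi$ incident to $F$, record its first edge in $F$, its number $k$ and its hull. The edges and numbers can be chosen in at most $4^{|F|}$ ways. By Lemma~\ref{walls}(a) and the prescribed colors, the sum of $v^{|F|}\mu_{Y_1,v}(\xi)$ over the $\xi$ with a given record is at most the product of the left sides of Eq.~(\ref{cancel}). This bound does not depend on $Y_1$, and its sum over records is at most $C^{|F|}$. The same argument applies to $\xi'$. Since $S$ contains at most $m$ cut edges, the sum over $F'$ and $\xi'$ at fixed $S$ is at most $C^m$.

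It remains to sum over $S$ and $F$. Let $\cC$ be the cluster with hull $S$, and let $F_0$ be the set of its edges in $F$. This cluster contains the first and last sites of $S$. It therefore consists of the clusters of $\xi$, and of $\zeta$ in $Y_2$, that are incident to $F_0$. Thus $S$ is determined by $\zeta$, $F_0$ and the record, and needs no separate sum. Finally, the $d$ coordinate projections of $S$ are connected, contain those of $x$, and have total size at most $m$. So there are at most $C^m$ possible sets of lines, and hence at most $C^m$ pairs $(F,F_0)$. This proves $w\le C^m\pi(\zeta)$, and with it Eq.~(\ref{onedrop}).

\emph{Step 2: changing a small region.} Put $r=\lceil\ln m\rceil$. Consider pairs $(\eta,\zeta)$ that differ only on a set of diameter at most $Cr$ whose boundary is closed in both. We join them by isolating the sites of that set, recoloring them, and opening the edges of $\zeta$. This path stays in the support of $\pi$. Its length, the weight ratios along it, and the number of pairs using a given move are at most $\exp(C_qr^d)$. For $m\ge m_*$, the sum over all such pairs therefore satisfies
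\begin{equation}
  \sum\pi(\eta)\,[u(\eta)-u(\zeta)]^2\le e^m\cE(u).
  \label{crude}
\end{equation}

\emph{Step 3: conclusion.} Assume $\pi(u)=0$. Let $\cB$ be the event that some connected set of $r$ edges contains at least $r/2$ walls. Take independent samples $\eta,\eta'$. If neither lies in $\cB$, every component $K_x$ has diameter less than $r$. We then pass from $\eta$ to $\eta'$ by exchanging one component at a time, which preserves the joint law, and apply Eq.~(\ref{crude}). Otherwise we use $[u(\eta)-u(\eta')]^2\le2u(\eta)^2+2u(\eta')^2$. The result is
\begin{equation}
  2\pi(u^2)\le|Y|^2e^m\cE(u)+4\pi(u^2\mathbf 1_\cB)+4\pi(\cB)\,\pi(u^2).
  \label{twocopy}
\end{equation}

For $\eta\in\cB$, select a family of occurring hulls as follows. If some hull has $|\partial S|\ge r$, take one such hull. Otherwise take a minimal family covering the walls in a set that witnesses $\cB$. By Eq.~(\ref{zbound}) and Lemma~\ref{walls}(b), the sum of $\prod z(S)$ over all possible families is at most $|Y|C^rq^{-cr}\le1/40$. In particular $\pi(\cB)\le1/40$.

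Let $U$ be the union of the selected hulls, and obtain $\hat\eta$ by resampling $U\cap Y$ from $\pi^m_{U\cap Y}$. Given that $\partial U$ is closed, and given the configuration outside $U$, the family occurs with probability at most $\prod z(S)$. Hence $\EE[\mathbf 1_\cB(\eta)u(\hat\eta)^2]\le\pi(u^2)/40$. Equations~(\ref{onedrop}) and~(\ref{crude}) cover the two kinds of families, and give
\[
  \pi(u^2\mathbf 1_\cB)\le
  2\,\EE\big[\mathbf 1_\cB(\eta)\,(u(\eta)-u(\hat\eta))^2\big]+\tfrac1{20}\pi(u^2)
  \le C^m\cE(u)+\tfrac1{20}\pi(u^2).
\]
Inserting this into Eq.~(\ref{twocopy}) completes the proof.
\end{proof}

\subsection{An entropy inequality}

Write $\KL(Q|\pi)$ for the relative entropy. Let $D_\pi(Q)$ be the sum of two conditional relative entropies of $Q$ with respect to $\pi$: one given the odd spins, and one given the even spins. Even--odd inequalities of this type, and their tensorization, were developed by Caputo and Parisi~\cite{CP}. We need three properties.

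(D1) If $Q$ and $\pi$ are both conditioned on the value of a statistic, the $Q$-average of the resulting $D$ is at most $D_\pi(Q)$. This is the chain rule.

(D2) If $\KL(\cdot|\pi_j)\le A\,D_{\pi_j}(\cdot)$ for every $j$, the same holds for $\bigotimes_j\pi_j$. Indeed, expand both sides by the chain rule over the factors. On the right, the $j$-th term is also conditioned on spins of later factors, and by convexity this only increases it.

(D3) If $\Var_\pi u\le A\,\cE(u)$ on a set $Y$, then $\KL(Q|\pi)\le CA|Y|\ln(1/\pi_{\min})\,D_\pi(Q)$, where $\pi_{\min}$ is the smallest nonzero probability. Indeed, for $Q=u^2\pi$ with $u\ge0$ one has $\KL(Q|\pi)\le C\ln(1/\pi_{\min})\Var_\pi u$~\cite[Corollary~A.4]{DSC}. Each term $\pi(\Var_xu)$ is at most the mean variance given the spins of the opposite parity. This is at most $D_\pi(Q)$, because $\Var\,u\le{\rm Ent}\,u^2$.

For given $m$, let $\cL$ be the collection of clusters with $\|\cC\|>m$, which we call \emph{large}. Let $Q^\cL$ denote its law under $Q$.

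\begin{proposition}
\label{entropy}
There is $C_1=C_1(d)\ge1$ such that, if $m_*\le m\le M$, $\ln|G|\le m^{3/2}$ and $Q\ll\pi_G$, then
\[
  \KL(Q|\pi_G)\le\KL(Q^\cL|\pi_G^\cL)+e^{C_1m}D_{\mu_{G,v}}(Q)+1 .
\]
\end{proposition}

\begin{proof}
Given $\cL$, both $\pi_G$ and $\mu_{G,v}$ reduce to $\pi^m_{G'}$ on the remaining set $G'$. By the chain rule and (D1), it suffices to prove $\KL(Q|\pi)\le e^{C_1m}D_\pi(Q)+1$ for $\pi=\pi^m_{G'}$.

Let $X$ and $X'$ consist of the sites whose first coordinate equals $0$ and $3m^2$, respectively, modulo $6m^2$. By Lemma~\ref{mixing}(b), the joint law of $[\eta]_X$ and $[\eta]_{X'}$ is at most $\exp(2^{-d})$ times the product law. Relative entropy with respect to a product is superadditive. So the relative entropies of these two statistics sum to at most $\KL(Q|\pi)+2^{-d}$. Equivalently, $\KL(Q|\pi)$ is at most $2^{-d}$ plus the sum of the two conditional relative entropies given $[\eta]_X$ and given $[\eta]_{X'}$.

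Each conditional reference measure is again of the form $\pi^m_{G''}$, so we can repeat this for the other coordinates. We obtain $2^d$ terms and a total error less than $1$. In each term the reference measure is a product of measures $\pi^m_Y$ with $|Y|\le(6m^2)^d$. Now apply Lemma~\ref{poincare}, (D3), (D2) and (D1), using $\ln(1/\pi_{\min})\le C_q|Y|$.
\end{proof}

\section{Post-quench evolution}
\label{evol}

\subsection{Time scales and coupled systems}

We count time $s$ in half-sweeps and update entire stars. The half-sweep $\Pi_s$, from time $s$ to $s+1$, then resamples from $\mu_{G,v}$ given the spins of one parity. Set
\[
  \gamma=\frac1{30d},\qquad \alpha=\delta^{2\gamma},\qquad N=4^{3d/\gamma},\qquad
  m_0=\Big\lceil\frac{\ln(1/\alpha)}{C_1}\Big\rceil ,
\]
and
\begin{equation}
  m_k=\min(N^km_0,M),\quad s_k=\lceil e^{3C_1m_k}\rceil,\quad
  n_k=4^{-k}M\delta^{-\gamma},\quad B_k=e^{2(k+1)M\delta^\gamma}.
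\end{equation}
Let $k_*$ be the first index with $m_k=M$. For $k<k_*$, put $V_k=s_{k+1}^d\,\delta^{-2d^2}$. Since $4^{k_*}\le\delta^{-\gamma/2}$, these definitions give
\begin{equation}
  s_0\le\delta^{-7\gamma},\qquad V_k\le C^{m_k},\qquad
  n_{k_*}\ge M\delta^{-\gamma/2}\gg\Gamma,\qquad \ln B_{k_*+1}=o(M).
  \label{scales}
\end{equation}

Let $T=\lfloor e^{(1-\varepsilon)\Gamma/(d+1)}\rfloor$, and let $\Lambda$ be the cube of radius $2T$ about the origin. A \emph{domain} is either $\Lambda$ or a union of pairwise nonadjacent rectangular boxes in $\Lambda$ of total volume at most $V_{k_*-1}$. In every domain $G$ we run the dynamics $\eta^G_s$ with free boundary conditions, started from $\mu_{G,v_i}$. All domains use the same update variables.

To couple the initial states, sample the edges in all domains by monotone coupling from the past with common randomness~\cite{PW,Grimmett}. Attach independent uniform colors to the sites, and give each cluster the color of its first site. The initial open edges then increase with $G$. Moreover, the process in a union of boxes consists of the processes in the individual boxes.

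Let $\cS_s$ be the event that no cluster with $\|\cC\|>M$ appears in $\Lambda$ up to time $s$, nor in any other domain up to time $\min(s,s_{k_*})$. Define the subprobability measures
\[
  \nu^G_s(\cA)=\PP(\eta^G_s\in\cA,\ \cS_s).
\]
We prove the following statement by induction on $k\le k_*$.

\medskip
\noindent$({\rm P}_k)$ \emph{For every domain $G$, time $s\le s_k$, set $X\subset G$ with $|X|\le n_k$, and event $\cA$ determined by $[\eta]_X$,}
\[
  \nu_s^G(\cA)\le B_k\,\pi_G(\cA)+e^{-n_k}.
\]

\subsection{Short times}

\begin{lemma}
\label{base}
Statement $({\rm P}_0)$ holds. Moreover, for $s\le s_0$, the cluster of a given site in $\eta^G_s$ has $\|\cC\|>M$ with probability at most $C^Me^{-\Gamma}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{walls}(a), the mean of $\exp(\sum_{\cC\in[\eta]_X}|\partial\bar\cC|)$ under $\mu_{G,v_i}$ is at most $C^{|X|}$. So the sum is at most $Cn_0$, except with probability $e^{-3n_0}$. In that case, by Eq.~(\ref{LW}), the clusters contain at most $W=\delta^{-d-2\gamma}$ sites.

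Explore $[\eta^G_s]_X$ site by site, and stop if more than $W$ sites are found. To do so, first reveal the whole initial configuration. Whenever a star at time $s$ is needed, reveal the updates in its backward light cone in chronological order. At most $N_{\rm up}=CWs_0^{d+1}$ updates are revealed.

Compare this experiment with the one in which the dynamics runs at $v_i$, for which $\mu_{G,v_i}$ is stationary. Each revealed update changes the log-likelihood ratio by at most $2dh$, with conditional mean at most $Ch^2$. By Azuma's inequality, except with probability $e^{-2n_0}$ under the true dynamics, the log-likelihood ratio is at most
\[
  Ch^2N_{\rm up}+Ch\sqrt{N_{\rm up}n_0}\le M\delta^{1/4}.
\]
Every event determined by the exploration therefore has probability at most $e^{M\delta^{1/4}}$ times its $\mu_{G,v_i}$-probability, plus $e^{-2n_0}$.

Apply this to the event that the exploration is stopped. Apply it also to the event that it finishes in $\cA$ with all $\|\cC\|\le M$, and use Lemma~\ref{mixing}(c), where $h|X|\le M\delta^{1/4}$. This proves $({\rm P}_0)$.

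For $X=\{x\}$, the exploration decides whether $\|\cC\|>M$, because $W\ge M^{d/(d-1)}$. By Eq.~(\ref{zbound}), this event has $\mu_{G,v_i}$-probability at most $C^M\theta^{-2M/d}=C^Me^{-\Gamma}$. The second claim follows.
\end{proof}

\subsection{From one time scale to the next}

The next lemma turns control of a few clusters into control of the whole configuration. It plays the role that hypercontractivity has, together with finite speed of propagation, in the work of Stroock and Zegarli\'nski~\cite{SZ}.

\begin{lemma}
\label{upgrade}
Assume $({\rm P}_k)$. If $k<k_*$, let $G$ be a domain with $|G|\le V_k$; if $k=k_*$, let $G=\Lambda$. Then, for all $s\ge s_k$ and all events $\cA$,
\begin{equation}
  \nu^G_s(\cA)\le B_{k+1}\,\pi_G(\cA)+2e^{-n_k/3}.
  \label{global}
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $k$ from $m,n,B,V$. A half-sweep followed by killing maps $\pi_G$ to a measure below $\pi_G$, so it suffices to treat $s=s_k$. Note that $\ln|G|\le m^{3/2}$ in both cases.

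\emph{Step 1: the large clusters.} Call a value $a$ of $\cL$ \emph{bad} at time $s$ if
\[
  \nu^G_s(\cL=a)>4B\,\pi_G(\cL=a).
\]
If $k=k_*$, there are no large clusters and no bad values. Otherwise put $J=\lfloor n/(4\ln(2V))\rfloor$. At most $(2V)^J\le e^{n/4}$ sets $X\subset G$ have $|X|\le J$. By Eq.~(\ref{scales}), $q^{-cm}\le(2V)^{-4}$ for large $q$.

Under $\pi_G$, $J$ given sites lie in distinct large clusters with probability at most $q^{-cmJ}\le(2V)^4e^{-n}$. By $({\rm P}_k)$, the values with at least $J$ clusters have $\nu_s^G$-mass at most $[B(2V)^4+1]e^{-3n/4}$ for $s\le s_k$.

Group the remaining bad values by the set $X$ of first sites of their clusters, and let $p_X$ be the mass of one group. The event $\cL=a$ implies $[\eta]_X=a$. Conversely, given $[\eta]_X=a$, it has $\pi_G$-probability at least $1-Vq^{-cm}\ge1/2$. So $({\rm P}_k)$ gives $p_X\le p_X/2+e^{-n}$, that is, $p_X\le2e^{-n}$.

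Summing over $X$ and $s\le s_k$, the probability that $\cS_{s_k}$ holds and a bad value is ever visited is at most $e^{-n/3}$.

\emph{Step 2: entropy balance.} Let $p$ be the probability that $\cS_{s_k}$ holds, no bad value is visited, and $\eta^G_{s_k}\in\cA$. We may assume $p>e^{-n}$. Condition the whole coupled process on this event. Let $Q_s$ be the conditional law of $\eta_s^G$, and let $I_s$ be the relative entropy of the conditioned history up to time $s$ with respect to the unconditioned one. Then $I_s$ increases with $s$, and $0\le I_s\le\ln(1/p)$.

The conditioned history lies in $\cS_s$ and avoids bad values. The log-sum inequality therefore gives
\begin{equation}
  \KL(Q_s^\cL|\pi_G^\cL)\le
  \sum_aQ_s^\cL(a)\ln\frac{Q^\cL_s(a)}{\nu^G_s(\cL=a)}+\ln(4B)\le I_s+\ln(4B).
  \label{largeKL}
\end{equation}
Define
\[
  \Phi_s=\KL(Q_s|\pi_G),\qquad D_s^+=\KL(Q_s|Q_s\Pi_s),\qquad
  D^-_{s+1}=\KL(Q_{s+1}|Q_s\Pi_s).
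\]
The spins of one parity do not change during a half-sweep, so $Q_{s+1}\Pi_s=Q_s\Pi_s$. Also, $\pi_G$ is proportional to $\mu_{G,v}$ on its support. The chain rule and data processing then give
\[
  \Phi_{s+1}=\Phi_s-D_s^++D^-_{s+1},\qquad
  D_{\mu_{G,v}}(Q_s)=D_s^-+D_s^+,\qquad
  D_{s+1}^-\le I_{s+1}-I_s .
\]
Put $y_s=\Phi_s-I_s-\ln(4B)-1$. Proposition~\ref{entropy} and Eq.~(\ref{largeKL}) yield $y_s\le e^{C_1m}(D_s^-+D_s^+)$ for $s\ge1$. Consequently
\begin{equation}
  y_{s+1}\le y_s-D_s^+\le y_s-\alpha D_s^+
  \le(1-\alpha e^{-C_1m})\,y_s+\alpha D_s^- .
\end{equation}
We have $y_1\le C_q|G|$, $\ \alpha e^{-C_1m}s_k\ge e^{C_1m}\gg\ln(C_q|G|)$, and $\sum_sD_s^-\le\ln(1/p)$. Hence $y_{s_k}\le1+\alpha\ln(1/p)$.

Since $Q_{s_k}$ is supported on $\cA$, we have $\Phi_{s_k}\ge-\ln\pi_G(\cA)$. Thus $p^{1+\alpha}\le4e^2B\,\pi_G(\cA)$. Using $p>e^{-n}$ and $\alpha n\le M\delta^\gamma$, we get $p\le B_{k+1}\pi_G(\cA)$. Adding the error from Step 1 proves the lemma.
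\end{proof}

We now complete the induction. Assume $({\rm P}_k)$ with $k<k_*$. Let $G$ be any domain, $|X|\le n_{k+1}$ and $s_k\le s\le s_{k+1}$. Surround the sites of $X$ by cubes of radius $s_{k+1}+3\delta^{-d}$. Repeatedly replace two overlapping or adjacent boxes by their bounding box; this does not increase the sum of the longest sides. Intersecting with $G$ gives a domain $G'$ with $|G'|\le V_k$.

Consider an edge within distance $s_{k+1}+2\delta^{-d}$ of $X$. By monotonicity and Lemma~\ref{mixing}(a), its initial states in $G$ and $G'$ differ with probability at most $q^{-c\delta^{-d}}$. The same bound holds for the event that the initial cluster of a given site has diameter at least $\delta^{-d}/2$. Hence, except with probability $e^{-n_0}$, the two initial configurations agree within distance $s_{k+1}+\delta^{-d}$ of $X$. In that case
\begin{equation}
  \eta^G_s=\eta_s^{G'}\quad\text{within distance $M+1$ of $X$, for all }s\le s_{k+1}.
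  \label{local}
\end{equation}
For $\cA$ determined by $[\eta]_X$, Lemmas~\ref{upgrade} and~\ref{mixing}(a) now give
\[
  \nu_s^G(\cA)\le B_{k+1}\big[\pi_G(\cA)+|X|q^{-c\delta^{-d}}\big]
  +2e^{-n_k/3}+e^{-n_0}\le B_{k+1}\pi_G(\cA)+e^{-n_{k+1}}.
\]
Earlier times are covered by $({\rm P}_k)$, so $({\rm P}_{k+1})$ holds.

\subsection{The metastable plateau}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We first bound the rate of escape from $\pi_G$. Perform a half-sweep one site at a time, starting from $\pi_G$. As long as no cluster has $\|\cC\|>M$, the law stays below $\pi_G$. An update at $y$ can create such a cluster only if the at most $2d$ clusters of the neighbors of $y$ have $\sum\|\cC\|\ge M-d$. By Lemma~\ref{walls}(a) and Eq.~(\ref{zbound}),
\begin{equation}
  (\pi_G\Pi_s)(\text{some cluster has }\|\cC\|>M)\le|G|\,C^M\theta^{-2M/d}=|G|\,C^Me^{-\Gamma}.
  \label{exit}
\end{equation}

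Fix a domain, a site $x$ and a time $s\le s_{k_*}$. We claim that the event that $\cS_s$ first fails at time $s$, through the cluster of $x$ in this domain, has probability at most $C^Me^{-\Gamma}$. For $s\le s_0$ this is Lemma~\ref{base}. For $s_k<s\le s_{k+1}$, pass to $G'$ by Eq.~(\ref{local}) with $X=\{x\}$. Then apply Eq.~(\ref{global}) at time $s-1$, followed by Eqs.~(\ref{exit}) and~(\ref{scales}).

Only domains that are single boxes need to be considered. There are at most $|\Lambda|C^M$ choices of the box, the site and the time $s\le s_{k_*}$. For later times, Eqs.~(\ref{global}) and~(\ref{exit}) in $\Lambda$ bound the failure probability by $|\Lambda|C^Me^{-\Gamma}$ per step. Altogether,
\begin{equation}
  \PP(\cS_T^{\,c})\le T|\Lambda|\,C^Me^{-\Gamma}\le C^Me^{-\varepsilon\Gamma}
  =\big(Cq^{-\varepsilon/d^2}\big)^M\longrightarrow0 .
  \label{survive}
\end{equation}

It remains to identify the energy. Choose $j=\lfloor n_{k_*}/2\rfloor$ edges within distance $T/2$ of the origin, at mutual distances at least $3\delta^{-d}$. Consider the indicators that their endpoints have different spins. By Lemma~\ref{mixing}(a), under $\pi_\Lambda$ these are independent up to a total-variation error $e^{-n_0}$. By Lemma~\ref{mixing}(a) and (c), their means are within $Ch$ of the equilibrium value at $\beta_i$, which tends to $(q-1)E_+/q$.

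Hoeffding's inequality shows that their average deviates from its mean by more than $\delta^{\gamma/4}$ with probability at most $3e^{-M/2}$. Apply $({\rm P}_{k_*})$ for $s\le s_{k_*}$ and Lemma~\ref{upgrade} for later times. Since $B_{k_*+1}=e^{o(M)}$, Eq.~(\ref{survive}) shows that this average, evaluated in $\eta^\Lambda_s$, tends to $(q-1)E_+/q$ in probability, uniformly in $s\le T$.

The backward light cones of these edges stay at distance at least $T/3$ from the boundary of $\Lambda$. By Lemma~\ref{mixing}(a), the conclusion therefore also holds for the infinite system, in which all edges are equivalent by symmetry. Finally, Eq.~(\ref{Gammalim}) and the choice of $\varepsilon$ give $T/2\ge\exp(\lambda\delta^{1-d}\ln q)$.
\end{proof}

\subsection{The approach to the ordered phase}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The argument is a quantitative form of Holley's free-energy method~\cite{Holley}. Now $q\ge2$ is arbitrary, and we work with spins only, on the torus. By Eq.~(\ref{betafo}), $c\ln q\le\bfo\le\beta\le C\ln q$. Let $\nu_s$ be the law after $s$ half-sweeps and $\mu_\beta$ the Gibbs measure, and put $\mathcal F_\beta=L^{-d}\KL(\nu_{2t}|\mu_\beta)$.

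The relative entropy is initially at most $C_qL^d$, and it decreases by $D_{\mu_\beta}(\nu_s)$ at each step $s\ge1$. So $D_{\mu_\beta}(\nu_s)\le C_qL^d/t$ for some $s\le2t$.

Take $L$ divisible by $R$, and condition on the spins in a grid of coordinate hyperplanes with spacing $R$. Their marginal has relative entropy at most $(\ln q+2d\beta)\,dL^d/R$. Given these spins, $\mu_\beta$ is a product over cubes of side $R-1$. The standard canonical-path bound~\cite{Sch,Mar} gives $\Var\,u\le C_qR^de^{C\beta R^{d-1}}\cE(u)$ in each cube, for any boundary condition. By (D1)--(D3) and the monotonicity of the relative entropy in time,
\[
  \mathcal F_\beta\le\frac{C\ln q}{R}+\frac{C_q\,q^{CR^{d-1}}}{t}.
\]
Choose $R=\lfloor c(\ln t/\ln q)^{1/(d-1)}\rfloor$, so that the last term is at most $C_qt^{-1/2}$. For $\hat\rho\ge\rho_0$ we obtain, as $\delta\to0$,
\begin{equation}
  \frac{\mathcal F_\beta}{\bfo\delta}\le\frac{C(\ln q)^{1/(d-1)}}{\rho_0}+o(1).
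  \label{Fbound}
\end{equation}

Let $e_t$ be the mean of $H/L^d$ at time $t$, and $e(b)$ its equilibrium value at inverse temperature $b$. For any $\beta'$,
\[
  0\le\mathcal F_{\beta'}=\mathcal F_\beta+(\beta'-\beta)\,e_t-\int_\beta^{\beta'}e(b)\,db .
\]
Take $\beta'=\beta\pm\bfo\delta$ and let $L\to\infty$. On both intervals of integration $e(b)$ tends to $d(q-1)E_-/q$ as $\delta\to0$. The two inequalities and Eq.~(\ref{Fbound}) give the theorem.
\end{proof}

\section{Conclusions}
\label{conclu}

For large $q$ and $d\ge3$, we have shown that the supercooled phase of the Potts model lives for a time $\exp[\Theta(\delta^{-(d-1)})]$ under heat-bath dynamics in infinite volume. The energy stays at $E_+$ up to an explicit positive value of $\hat\rho=(\ln t)^{1/(d-1)}\delta$, and approaches $E_-$ as $\hat\rho$ grows. In three dimensions the exponent of $\ln t$ is thus $1/2$, and the scaling with exponent $3/2$ proposed in Ref.~\cite{PRV} cannot hold for all $q\ge3$.

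Theorem~\ref{thm1} does not cover $q=6$, nor a value $\beta_i<\bfo$ kept fixed as $\delta\to0$. In those cases we have proved only the upper bound. We expect the same exponent whenever the transition is of first order. The fit of Ref.~\cite{PRV} corresponds to $\ln\tau$ between about $3.9$ and $6.3$, and may describe a preasymptotic regime.

We have also not proved that the energy jumps at a single value of $\hat\rho$, nor an upper bound with the constant $\lambda_d$. Both questions seem to require control of the growth of supercritical droplets when several ordered phases compete.

\end{document}
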